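\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem*{thm0}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\conn}{\longleftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle_p}
\newcommand{\vep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The one-arm exponent on Cayley graphs]{The one-arm exponent for mean-field percolation on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every number in $[1,2]$ is the one-arm exponent of critical bond percolation on some Cayley graph. More precisely, if $f(r)/r$ and $r^2/f(r)$ are nondecreasing, then there is a Cayley graph of a solvable group that satisfies the triangle condition and on which the critical cluster reaches distance $r$ with probability of order $1/f(r)$. In particular, the one-arm and correlation length exponents of a transitive graph need not exist. On the product of $\Z\wr\Z$ with a large cyclic group, with a natural generating set, these exponents are $4/3$ and $3/4$.
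\end{abstract}

\maketitle

{\small
\noindent{\it MSC 2020.} 60K35, 82B43, 20F69, 60B15.

\noindent{\it Key words and phrases.} Percolation, Cayley graph, one-arm exponent, lace expansion, speed of random walk.
}

\section{Introduction and main result}

The subject of this paper is the one-arm probability of critical Bernoulli bond percolation on a Cayley graph,
\[
 \gamma(r):=\P_{p_c}(o\conn B_r^c),
\]
where $B_r$ is the ball of radius $r$ around the identity $o$ in the graph metric. If $\gamma(r)=r^{-\rho+o(1)}$, then $\rho$ is called the \emph{one-arm exponent}.

On a Cayley graph that satisfies the triangle condition, the exponents for the volume of clusters are those of a tree. The one-arm exponent is not determined in this way, because it depends on how the cluster sits inside the graph. Two values are known to occur: $\rho=2$ on $\Z^d$ in high dimensions \cite{KN11}, and $\rho=1$ on nonamenable graphs such as trees \cite{Hut20}. The usual explanation \cite[Section 3]{Hut20} is that random walk is diffusive in the first case and ballistic in the second. This raises two questions. Which other values are possible? Does the exponent always exist? The simplest form of our answer is as follows.

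\begin{thm0}
For every $\rho\in[1,2]$ there is a Cayley graph of a finitely generated group that satisfies the triangle condition and on which
\[
 c\,r^{-\rho}\le \P_{p_c}(o\conn B_r^c)\le C\,r^{-\rho}\qquad\text{for all }r\ge1,
\]
for some $C\ge c>0$. There is also such a graph on which the one-arm exponent does not exist.
\end{thm0}

We can in fact prescribe the whole function $\gamma$ up to constants. To state this we need to describe the graphs and the functions.

Let $\Gamma$ be an infinite group with identity $e$ and a finite symmetric generating set $S\not\ni e$, and write $|g|$ for the word length. We say that $\Gamma$ has \emph{superpolynomial growth} if for every $d$ there is $c_d>0$ such that $\#\{g:|g|\le r\}\ge c_dr^d$ for all $r\geq 1$.

\begin{defn}
The \emph{$N$-fold blow-up} $G_N=G_N(\Gamma,S)$ is the Cayley graph of $\Gamma\times\Z_N$ with generating set $S\times\Z_N$, where $\Z_N:=\Z/N\Z$. That is, $(g,i)$ is adjacent to $(gs,j)$ for all $s\in S$ and $i,j\in\Z_N$.
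\end{defn}

We write $o=(e,0)$, and $|x|$ for the distance from $o$ to $x$ in $G_N$. If $x=(g,i)$, then $|g|\le|x|\le|g|+2$. The two-point function, the susceptibility and the correlation length (of order one) are
\[
 \tau_p(x):=\P_p(o\conn x),\qquad \chi(p):=\sum_x\tau_p(x),\qquad
 \xi(p):=\frac1{\chi(p)}\sum_x|x|\,\tau_p(x).
\]
The \emph{triangle condition} is the statement that $\sum_{x,y}\tau_{p_c}(x)\tau_{p_c}(x^{-1}y)\tau_{p_c}(y)<\infty$.

\begin{defn}
A function $f:[1,\infty)\to[1,\infty)$ is \emph{admissible} if $f(1)=1$ and both $f(r)/r$ and $r^2/f(r)$ are nondecreasing.
\end{defn}

An admissible function is an increasing bijection. We always write $\varphi$ for its inverse, which satisfies $\varphi(1)=1$ and
\begin{equation}\label{e:phi}
 (n/m)^{1/2}\le \varphi(n)/\varphi(m)\le n/m\qquad\text{for }1\le m\le n.
\end{equation}
We use $\asymp$ for equality up to positive multiplicative constants, for $r$ large or for $p<p_c$ close to $p_c$.

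\begin{thm}[The one-arm probability on Cayley graphs]\label{thm:main}
In each of the following cases, $G_N(\Gamma,S)$ satisfies the triangle condition and the stated bounds when $N$ is sufficiently large.

(a) For every admissible $f$ there are a solvable group $\Gamma$ of exponential growth and a generating set $S$ such that
\[
 \gamma(r)\asymp\frac1{f(r)}\qquad\text{and}\qquad \xi(p)\asymp\varphi\Big(\frac1{p_c-p}\Big).
\]

(b) If $\Gamma=\Z\wr\Z$ with its standard generators, then
\[
 \gamma(r)\asymp r^{-4/3}\qquad\text{and}\qquad\xi(p)\asymp(p_c-p)^{-3/4}.
\]

(c) If $\Gamma$ is any amenable group of superpolynomial growth, with any $S$, then
\[
 c\,r^{-2}\le\gamma(r)\le C\,r^{-1}.
\]
\end{thm}

Some comments on the theorem and on earlier work follow.

\begin{rk}
Taking $f(r)=r^\rho$ gives the first statement of the unnumbered theorem, with correlation length exponent $1/\rho$. For the second statement, let $\log f(r)$ be piecewise linear in $\log r$, with slopes $1$ and $2$ alternating on rapidly growing intervals. Then $-\log\gamma(r)/\log r$ has limit inferior $1$ and limit superior $2$, and the correlation length exponent does not exist either. The volume exponents take their mean-field values on all of these graphs, see \eqref{e:mf}.
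\end{rk}

\begin{rk}
Kozma and Nachmias \cite{KN11} proved that $\gamma(r)\asymp r^{-2}$ on $\Z^d$ in high dimensions, and by \cite{FH17} this holds for the nearest-neighbor lattice when $d\ge11$. Hutchcroft \cite{Hut20} proved that $\gamma(r)\asymp r^{-1}$ when the critical two-point function is a bounded operator on $\ell^2$. A recent preprint \cite{Ope26} establishes that hypothesis for all nonamenable transitive graphs. Outside the mean-field setting there is the planar value $5/48$ \cite{LSW02}. We do not know of an earlier locally finite transitive graph for which the exponent was shown to take any other value, or shown not to exist.
\end{rk}

\begin{rk}
The corresponding problem for the speed of random walk is well understood. The speed is at least diffusive on every infinite group \cite{LP13}, and it is of order $n^{3/4}$ on $\Z\wr\Z$ \cite{Ers04,Rev03}. Amir and Vir\'ag \cite{AV17} realized all speed exponents in $[\frac34,1)$, and Brieussel and Zheng \cite{BZ21} realized every function that satisfies \eqref{e:phi}. The groups in part (a) are the solvable diagonal products of \cite{BZ21}, with minor changes. The estimates of Section~\ref{sec:groups} are versions of their metric and speed estimates. We prove them in full because we need a bound that holds along every path.
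\end{rk}

\begin{rk}
The main difficulty is to pass from random walk to percolation. The lace expansion \cite{HS90} writes $\tau_p$ as the Green's function of a signed kernel of infinite range. There is no Fourier transform to analyze this kernel with, and no general principle says that the speed survives such a perturbation. (The use of the expansion beyond abelian groups is raised in \cite[Section 1]{BCHSS05} and \cite[Section 1.3]{Hut22}.) We prove a two-sided infrared bound in all unitary representations at once. It shows that percolation and random walk give comparable means to every conditionally negative definite function. This gives the lower bounds. For the upper bounds we apply it to a height function and then study the heights along open paths. The comparison of quadratic forms and of traces that we use comes from the theory of return probabilities on groups \cite{BPS12,PS00}.
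\end{rk}

\begin{rk}
We pass from $\xi$ to $\gamma$ without pointwise estimates on $\tau_{p_c}$. The lower bound uses the inequality of Duminil-Copin and Tassion \cite{DT16}; see \cite{EGPS25} for a related argument on $\Z^d$. The upper bound uses the intrinsic one-arm argument of \cite{KN09}. After discarding unusually large clusters, we bound large displacements by their expected number. Hulshof \cite{Hul15} treats the long edges of long-range percolation in this way, and finds that the fourth moment is the threshold. We combine the scales by dyadic chaining, as Holmes and Perkins \cite{HP20} do on $\Z^d$.
\end{rk}

\begin{rk}
Part (c) shows that the range from $r$ to $r^2$ in part (a) is optimal for large blow-ups of amenable groups of superpolynomial growth. The bound $\gamma(r)\le C/r$ needs only the triangle condition. We do not prove that the triangle condition alone implies $\gamma(r)\ge cr^{-2}$, and we do not prove part (b) for $N=1$.
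\end{rk}

\subsection{Notation and definitions}

\subsubsection*{General notation}
The constants $c$ and $C$ are positive and finite, and they may change from line to line. They may depend on the graph and on $f$, but not on $p$ or on any length scale. Convolution on a group is $(F*F')(x):=\sum_yF(y)F'(y^{-1}x)$, and $\delta$ is the indicator of the identity. We regard functions on $\Gamma$ as functions on $\Gamma\times\Z_N$ through the projection.

\subsubsection*{Notation for percolation}
We write $\Ccal$ for the cluster of $o$ and $d_\Ccal$ for the graph distance in the open subgraph. A \emph{geodesic} is a shortest open path. The BK inequality \cite{BK85} bounds the probability that increasing events occur on disjoint sets of edges by the product of their probabilities. On every Cayley graph, $\chi(p)<\infty$ for $p<p_c$, see \cite{DT16}. If the triangle condition holds, then
\begin{equation}\label{e:mf}
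 \frac{c}{p_c-p}\le\chi(p)\le\frac C{p_c-p}\quad(p<p_c),\qquad \P_{p_c}(|\Ccal|\ge n)\le \frac C{\sqrt n}\quad(n>0).
\end{equation}
These bounds are due to \cite{AN84,BA91}; see \cite{Hut22} for proofs that cover all Cayley graphs.

For $p<p_c$ and a function $F$ on the vertices, let $\av F:=\chi(p)^{-1}\sum_x\tau_p(x)F(x)$. For each $x\in\Ccal$ choose a geodesic $\omega^x$ from $o$ to $x$ by some fixed rule, and for a function $F$ of paths let
\[
 \av F:=\frac1{\chi(p)}\,\E_p\Big[\sum_{x\in\Ccal}F(\omega^x)\Big].
\]
Write $L(\omega)$ for the length of a path $\omega$. Summing over the vertices of $\omega^x$ and using the BK inequality gives
\begin{equation}\label{e:length}
 \xi(p)\le\av L\le\chi(p).
\end{equation}

\subsubsection*{Notation for groups}
Let $D$ be the uniform distribution on $S$, and let $(X_j)$ be the random walk on $\Gamma$ with step distribution $D$ and $X_0=e$.

A function $\psi:\Gamma\to[0,\infty)$ is \emph{conditionally negative definite} (CND) if $\psi(g^{-1}g')=\|\Psi(g)-\Psi(g')\|^2$ for some map $\Psi$ from $\Gamma$ to a Hilbert space. Distances in $\ell^1$ are squared Hilbert distances, so $\psi$ is CND whenever $\psi(g^{-1}g')$ is an $\ell^1$ distance. By Schoenberg's theorem \cite[Appendix C]{BHV08}, if $\psi$ is CND and $a>0$, then there are a unitary representation $\pi$ and a unit vector $v$ such that
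\begin{equation}\label{e:schoen}
 \exp(-a\psi(g))=\langle\pi(g)v,v\rangle\qquad\text{for all }g\in\Gamma.
\end{equation}

A \emph{height function} is a homomorphism $h:\Gamma\to\Z$ with $|h|\le1$ on $S$. Given $h$ and a path $\omega$ that starts at the identity, let $R(\omega):=\max_i|h(\omega_i)|$. For an integer $k\ge1$, let $T_k(\omega)$ be the largest number of subpaths, with no steps in common, whose two endpoints differ in height by at least $k$. Paths in $G_N$ project to paths in the Cayley graph of $(\Gamma,S)$, and the projection preserves $R$ and $T_k$.

\subsection{The structure of this paper}
Section~\ref{sec:lower} states two propositions, one about percolation and one about groups, and derives the lower bounds in Theorem~\ref{thm:main} from them. Section~\ref{sec:upper} derives the upper bounds. The propositions are proved in Sections~\ref{sec:lace} and~\ref{sec:groups}.

\section{Proof of the lower bounds in Theorem \ref{thm:main}}\label{sec:lower}

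The first proposition compares percolation with a random walk that runs for about $\chi(p)$ steps.

\begin{prop}\label{prop:compare}
Let $\Gamma$ have superpolynomial growth. If $N$ is sufficiently large, then $G_N(\Gamma,S)$ satisfies the triangle condition, and for every $p\in[p_c/2,p_c)$ and every CND function $\psi$ on $\Gamma$,
\begin{equation}\label{e:compare}
 \tfrac14\,\E[\psi(X_\zeta)]\le\av\psi\le2\,\E[\psi(X_\zeta)].
\end{equation}
Here $\zeta$ is independent of the walk and geometric on $\{0,1,2,\dots\}$ with mean $\chi(p)$.
\end{prop}

The second proposition supplies the groups.

\begin{prop}\label{prop:groups}
Let $f$ be admissible. There are a solvable group $\Gamma$ of exponential growth, a generating set $S$ and a height function $h$ such that the following hold for all sufficiently large real $n$.

(i) There is a CND function $\psi$ such that $\psi(g)\le C|g|$ for all $g$ and $\E[\psi(X_j)]\ge c\varphi(n)$ for all $j\ge n$.

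(ii) There is an integer $k\ge1$ with $n/k\le C\varphi(n)$ such that, for every $g$ and every path $\omega$ from $e$ to $g$ in the Cayley graph,
\begin{equation}\label{e:word}
 |g|\le Ck\,T_k(\omega)+C\varphi(n)\big(1+R(\omega)/\sqrt n\big).
\end{equation}
\end{prop}

In this section and the next, $N$ is fixed and large enough for Proposition~\ref{prop:compare}, so that \eqref{e:mf} holds. Let $\xi_2(p):=\av{|\cdot|^2}^{1/2}\ge\xi(p)$. This is finite for $p<p_c$, see \eqref{e:sigma3}.

\begin{lem}\label{lem:lower}
If $p<p_c$, $r\ge1$ and $\xi_2(p)>9r$, then $\gamma(r)\ge\frac14(p_c-p)$.
\end{lem}

\begin{proof}
For a set $\Lambda$ with $o\in\Lambda\subseteq B_r$ define
\[
 \Phi_p(\Lambda):=p\sum_{x\in\Lambda}\ \sum_{y\notin\Lambda,\,y\sim x}\P_p(o\conn x\text{ in }\Lambda).
\]
Let $z\notin\Lambda$. Cutting an open path at its first exit from $\Lambda$ and using the BK inequality gives
\[
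 \tau_p(z)\le p\sum_{x\in\Lambda}\ \sum_{y\notin\Lambda,\,y\sim x}\P_p(o\conn x\text{ in }\Lambda)\,\tau_p(y^{-1}z).
\]
In this sum $|z|\le|y^{-1}z|+2r$. So $\Phi_p(\Lambda)\le\frac12$ would give $\xi_2^2\le r^2+\frac12(\xi_2+2r)^2$, and hence $\xi_2\le9r$. It follows that $\Phi_{p'}(\Lambda)\ge\Phi_p(\Lambda)>\frac12$ for all such $\Lambda$ and all $p'\ge p$. The differential inequality of \cite{DT16} implies that
\[
 \frac{\mathrm d}{\mathrm dp'}\P_{p'}(o\conn B_r^c)\ge\big(1-\P_{p'}(o\conn B_r^c)\big)\min_{o\in\Lambda\subseteq B_r}\Phi_{p'}(\Lambda).
\]
Integrating from $p$ to $p_c$ gives $\gamma(r)\ge1-\exp(-\frac12(p_c-p))\ge\frac14(p_c-p)$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:main} subject to Propositions \ref{prop:compare} and \ref{prop:groups}]
Write $\chi=\chi(p)$, and note that $\P(\zeta\ge\chi)\ge(1+1/\chi)^{-\chi-1}\ge\frac14$.

For part (a), take the group of Proposition~\ref{prop:groups} and the function $\psi$ of (i) with $n=\chi$. By \eqref{e:compare},
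\begin{equation}\label{e:xilow}
 \xi(p)\ge c\av\psi\ge c\,\varphi(\chi).
\end{equation}

For part (b), let $\varphi(n)=n^{3/4}$. An element of $\Z\wr\Z$ is a pair $g=(\eta,h)$, where $\eta:\Z\to\Z$ is a finitely supported lamp configuration and $h\in\Z$ is the position of a cursor. A standard generator changes either $h$ or $\eta(h)$ by $\pm1$. The function $\psi(g):=\|\eta\|_1$ is CND, because $\psi(g^{-1}g')=\|\eta-\eta'\|_1$. If $\omega$ is a path from $e$ to $g$, then all lamps can be set in one sweep of $[-R(\omega),R(\omega)]$, so
\begin{equation}\label{e:zwrz}
 \psi(g)\le|g|\le\psi(g)+5R(\omega).
\end{equation}
The first $j$ steps of the random walk have $\E[R]\le C\sqrt j$, while $\E|X_j|$ is of order $j^{3/4}$ \cite{Ers04,Rev03}. Hence $\E[\psi(X_j)]$ is of order $j^{3/4}$, and \eqref{e:compare} gives
\begin{equation}\label{e:zwrzpsi}
 \av\psi\asymp\chi^{3/4}.
\end{equation}
So \eqref{e:xilow} holds here too.

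For part (c), let $\varphi(n)=\sqrt n$. An infinite amenable group admits a nonconstant harmonic map $\Psi$ into a Hilbert space that is equivariant for an action by affine isometries, see \cite{LP13}. The function $\psi(g):=\|\Psi(g)-\Psi(e)\|^2$ is CND and is at most $C|g|^2$. Since $\Psi(X_j)$ is a martingale whose steps have constant positive variance, $\E[\psi(X_j)]=cj$. Thus \eqref{e:compare} gives $\xi_2(p)^2\ge c\chi$.

In all three cases, \eqref{e:mf} and \eqref{e:phi} now give $\xi_2(p)\ge c\varphi(1/(p_c-p))$ for $p$ close to $p_c$, and in cases (a) and (b) the same bound holds for $\xi(p)$. Let $f=\varphi^{-1}$ and take $p=p_c-\vep/f(r)$. By \eqref{e:phi}, $\xi_2(p)\ge c\vep^{-1/2}r$, which exceeds $9r$ if $\vep$ is a small enough constant. Lemma~\ref{lem:lower} gives $\gamma(r)\ge\vep/(4f(r))$.
\end{proof}

\section{Proof of the upper bounds in Theorem \ref{thm:main}}\label{sec:upper}

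We use two lemmas. The first says that the height along a geodesic moves no faster than a random walk, on any scale. The second turns a bound on $\xi$ into a bound on $\gamma$.

\begin{lem}\label{lem:trav}
For every height function, every $p\in[p_c/2,p_c)$ and every integer $k\ge1$,
\[
 \av{T_k}\le C\chi(p)/k^2\qquad\text{and}\qquad\av R\le C\sqrt{\chi(p)}.
\]
\end{lem}

\begin{lem}\label{lem:upper}
If $f$ is admissible and $\xi(p)\le C\varphi(\chi(p))$ for all $p\in[p_c/2,p_c)$, then $\gamma(r)\le C/f(r)$ for all $r\ge1$.
\end{lem}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:main} subject to Propositions \ref{prop:compare} and \ref{prop:groups}]
By Lemma~\ref{lem:upper} and \eqref{e:mf}, it suffices to show that $\xi(p)\le C\varphi(\chi)$. By \eqref{e:length} we may assume that $\chi$ is large.

For part (a), apply \eqref{e:word} with $n=\chi$ to the projection of each $\omega^x$. Lemma~\ref{lem:trav} gives
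\[
 \xi(p)\le2+Ck\av{T_k}+C\varphi(\chi)\big(1+\av R/\sqrt\chi\big)\le C\chi/k+C\varphi(\chi)\le C\varphi(\chi).
\]
For part (b), \eqref{e:zwrz}, \eqref{e:zwrzpsi} and Lemma~\ref{lem:trav} give $\xi(p)\le2+\av\psi+5\av R\le C\chi^{3/4}$. For part (c), use \eqref{e:length} and $\varphi(n)=n$.
\end{proof}

Both lemmas need higher moments, while Proposition~\ref{prop:compare} controls only means. We close this gap first. For real $n\ge1$ let $\tau^{(n)}(x):=\P_{p_c}(d_\Ccal(o,x)\le n)$.

\begin{lem}\label{lem:moments}
Let $\ell\ge0$ be a function on $\Gamma\times\Z_N$ with $\ell(xy)\le\ell(x)+\ell(y)$, and let $f$ be admissible. If $\av\ell\le C\varphi(\chi(p))$ for all $p\in[p_c/2,p_c)$, then for every integer $q\ge0$ and all $n\geq 1$,
\[
 M_q(n):=\frac1n\sum_x\tau^{(n)}(x)\,\ell(x)^q\le C_q\,\varphi(n)^q.
\]
\end{lem}

\begin{proof}
Close each open edge independently with probability $1/(2n)$. A given path of length at most $n$ survives with probability at least $\frac12$. So $\tau^{(n)}\le2\tau_p$ for $p=p_c(1-1/(2n))$, as in \cite{Sap10}. Together with \eqref{e:mf} and \eqref{e:phi}, this proves the cases $q=0$ and $q=1$.

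Let $n\ge2$. If $n<d_\Ccal(o,x)\le3n/2$, then a geodesic from $o$ to $x$ has at least $n/4$ vertices that cut it into two pieces of length at most $n$. By the BK inequality,
\[
 \tau^{(3n/2)}\le\tau^{(n)}+\frac4n\,\tau^{(n)}*\tau^{(n)}.
\]
For $q\ge2$ we have $(a+b)^q\le a^q+b^q+2^q(a^{q-1}b+ab^{q-1})$, and therefore
\[
 M_q(3n/2)\le\big(1+8M_0(n)\big)M_q(n)+2^{q+3}M_1(n)M_{q-1}(n).
\]
H\"older's inequality gives $M_{q-1}\le M_0^{1/q}M_q^{1-1/q}$. By Young's inequality, the last term above is then at most $M_q(n)+C_q\varphi(n)^q$. Hence
\[
 M_q(3n/2)\le C_0M_q(n)+C_q\varphi(n)^q,
\]
where $C_0$ does not depend on $q$. Take $q$ so large that $(3/2)^{q/2}\ge2C_0$. By \eqref{e:phi},
\[
 \frac{M_q(3n/2)}{\varphi(3n/2)^q}\le\frac12\,\frac{M_q(n)}{\varphi(n)^q}+C_q.
\]
Since $M_q$ is bounded on $[1,3]$, the lemma follows by induction for all large $q$. H\"older's inequality gives the remaining values of $q$.
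\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trav}]
We use a discrete form of the Garsia--Rodemich--Rumsey inequality \cite{GRR70}: for real numbers $z_0,\dots,z_m$,
\begin{equation}\label{e:grr}
 |z_m-z_0|^6\le Cm\,\Sigma,\qquad\text{where}\quad\Sigma:=\sum_{0\le i<j\le m}\frac{|z_j-z_i|^6}{(j-i)^3}.
\end{equation}
To prove it, let $a=\lceil\log_2(m+1)\rceil$, and let $i_0,\dots,i_a$ be independent, with $i_j$ uniform on $\{0,\dots,\min(2^j-1,m)\}$. For $j<a$, each value of the pair $(i_j,i_{j+1})$ has probability at most $4^{-j}$, and $|i_j-i_{j+1}|<2^{j+1}$. So $\E|z_{i_j}-z_{i_{j+1}}|^6\le16\cdot2^j\Sigma$. Summing sixth roots over $j$ gives $\E|z_0-z_{i_a}|\le C(m\Sigma)^{1/6}$. As $i_a$ is uniform on $\{0,\dots,m\}$, the same bound holds with $z_m$ in place of $z_0$, and \eqref{e:grr} follows.

The function $|h|$ is CND, so \eqref{e:compare} gives $\av{|h|}\le2\sqrt\chi$. By Lemma~\ref{lem:moments}, $\sum_x\tau^{(m)}(x)|h(x)|^6\le Cm^4$. Write $h_i=h(\omega_i)$. Cutting $\omega^x$ at its $i$th and $j$th vertices and using the BK inequality, we get
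\[
 \Big\langle\sum_{0<j-i\le m}|h_j-h_i|^6\Big\rangle_p
 \le\frac1\chi\sum_{u,v,x}\tau_p(u)\,\tau^{(m)}(u^{-1}v)\,|h(u^{-1}v)|^6\,\tau_p(v^{-1}x)\le C\chi m^4.
\]
Define $\Sigma_k(\omega):=\sum_{0<j-i\le k^2}|h_j-h_i|^6/(j-i)^3$. Splitting this sum according to the dyadic scale of $j-i$ shows that $\av{\Sigma_k}\le C\chi k^2$.

Among the subpaths counted by $T_k$, at most $L/k^2$ are longer than $k^2$. By \eqref{e:grr}, each of the others contributes at least $ck^4$ to $\Sigma_k$, and different subpaths contribute through different pairs $(i,j)$. Thus $T_k\le L/k^2+Ck^{-4}\Sigma_k$, and with \eqref{e:length} this gives the first bound. The second follows from $R\le k(T_k+1)$ with $k=\lceil\sqrt\chi\,\rceil$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
We work at $p_c$. For an integer $n\geq 1$, let $H(n)$ be the supremum, over all subgraphs of $G_N$, of the probability that percolation on the subgraph produces a vertex at intrinsic distance $n$ from $o$. Let $\Fcal_j$ be generated by revealing all edges that have an endpoint at intrinsic distance less than $j$ from $o$. It determines the vertices at intrinsic distance at most $j$ and all geodesics from $o$ to them.

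Call $v$ \emph{$m$-extendable} if some geodesic from $o$ passes through $v$ and continues for $m$ more steps. If $d_\Ccal(o,v)=j$, then this continuation is a geodesic in the subgraph of edges not revealed by $\Fcal_j$. Hence
\begin{equation}\label{e:regen}
 \P_{p_c}(v\text{ is $m$-extendable}\mid\Fcal_j)\le H(m)\qquad\text{on }\{d_\Ccal(o,v)=j\}.
\end{equation}

We recall from \cite{KN09} why
\begin{equation}\label{e:intrinsic}
 H(n)\le C/n.
\end{equation}
If the cluster has at most $\vep n^2$ vertices, then some intrinsic sphere with radius in $[n,2n]$ has at most $\vep n$ vertices. Apply \eqref{e:regen}, which also holds in subgraphs, at the first such radius. With \eqref{e:mf} this gives $H(3n)\le C/(\sqrt\vep\,n)+\vep nH(n)^2$. If $H(n)\le M/n$ and $\vep=M^{-4/3}$, then $H(3n)\le(C+1)M^{2/3}/n$, which is at most $M/(3n)$ when $M$ is large. Induction and monotonicity give \eqref{e:intrinsic}.

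Now let $r\ge2$ and $n=\lceil f(r)\rceil$. For each power of two $m\le n$ define
\[
 Y_m:=\frac1{m^2}\sum_{(u,v)}|u^{-1}v|^5,\qquad Z_m:=\frac1m\sum_v|v|^5.
\]
The first sum is over pairs such that $v$ is $m$-extendable, $u$ lies on a geodesic from $o$ to $v$, $d_\Ccal(o,u)\le n$ and $d_\Ccal(u,v)\le4m$. The second is over $m$-extendable $v$ with $d_\Ccal(o,v)\le4m$. By \eqref{e:regen}, the BK inequality and Lemma~\ref{lem:moments},
\[
 \E_{p_c}[Y_m]\le\frac{H(m)}{m^2}\sum_{u,v}\tau^{(n)}(u)\,\tau^{(4m)}(u^{-1}v)\,|u^{-1}v|^5\le\frac{Cn}{m^2}\,\varphi(m)^5.
\]
In the same way, $\E_{p_c}[Z_m]\le C\varphi(m)^5/m\le Cn\varphi(m)^5/m^2$. Let $U:=\sum_m(Y_m^{1/5}+Z_m^{1/5})$. By Minkowski's inequality and \eqref{e:phi},
\begin{equation}\label{e:U}
 \E_{p_c}[U^5]^{1/5}\le Cn^{-1/5}\varphi(n)\sum_m(m/n)^{\frac12-\frac25}\le Cn^{-1/5}\varphi(n).
\end{equation}

Consider a geodesic $\omega_0=o,\dots,\omega_L$ with $1\le L<n$, and let $a=\lfloor\log_2(L+1)\rfloor$. For $0\le j<a$, choose $v_j$ independently and uniformly from $\{\omega_{L-i}:2^j\le i<2^{j+1}\}$. Then $v_0=\omega_{L-1}$, and $v_j$ is $2^j$-extendable. The average of $|v_{j+1}^{-1}v_j|^5$ is at most $Y_{2^j}$. Since $L<2^{a+1}$, the average of $|v_{a-1}|^5$ is at most $Z_{2^{a-1}}$. Averaging the triangle inequality along $o,v_{a-1},\dots,v_0,\omega_L$ gives $|\omega_L|\le1+U$.

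So if $o\conn B_r^c$, then either some vertex is at intrinsic distance $n$ from $o$, or $U>r-1$. By \eqref{e:intrinsic}, \eqref{e:U} and Markov's inequality,
\[
 \gamma(r)\le\frac Cn+\frac{C\varphi(n)^5}{n(r-1)^5}\le\frac C{f(r)}.\qedhere
\]
\end{proof}

\section{The proof of Proposition \ref{prop:compare}}\label{sec:lace}

In this section $p<p_c$, we write $\tau=\tau_p$ and $\chi=\chi(p)$, and constants do not depend on $N$. Let $J$ be $p$ times the indicator of $S\times\Z_N$, and let $\lambda:=\sum_xJ(x)=pN|S|$. The weight $W(x):=(1+|x|)^2$ satisfies $W(xy)\le W(x)W(y)$, so the norm $\|F\|_W:=\sum_xW(x)|F(x)|$ is submultiplicative under convolution. Define
\[
 \sigma:=W\tau,\qquad\tilde\sigma:=4J*\sigma,\qquad b(p):=\|\tilde\sigma*\sigma*\sigma*\sigma\|_\infty.
\]
A self-avoiding path from $o$ to $x$ can be cut into three consecutive (possibly trivial) pieces in at least $W(x)/2$ ways. The BK inequality therefore gives
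\begin{equation}\label{e:sigma3}
 \sigma\le2\tau^{*3}.
\end{equation}
Each $\tau_p(x)$ is continuous on $[0,p_c)$. By \eqref{e:sigma3} and dominated convergence, $p\mapsto\sigma$ is continuous in $\ell^1$. So $b$ is continuous on $[0,p_c)$, and $b(0)=0$.

The following claim contains what we need from the lace expansion.

\begin{claim}\label{claim:lace}
If $b(p)\le1/18$, then there is a function $\Theta$ with $\Theta(x)=\Theta(x^{-1})$ and $\|\Theta\|_W\le18\,b(p)$ such that $\delta-J-\Theta$ is the convolution inverse of $\tau$.
\end{claim}

We first use the claim to prove the proposition. For a summable function $F$ on $\Gamma\times\Z_N$, let $\bar F(g):=\sum_iF(g,i)$. This operation respects convolution, and $\bar J=\lambda D$. For a unitary representation $\pi$ of $\Gamma$ and $F\in\ell^1(\Gamma)$, let $\pi(F):=\sum_gF(g)\pi(g)$, and put $\Delta:=I-\pi(D)\ge0$. Set $\vep:=1/(72|S|)$.

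\subsubsection*{The infrared bound}
Suppose that $b(p)\le\vep$. Summing the identity $(\delta-J-\Theta)*\tau=\delta$ gives $1-\lambda-\sum_x\Theta(x)=1/\chi$. In particular $\lambda\le\frac54$, and
\[
 \pi(\bar\tau)^{-1}=\chi^{-1}I+\lambda\Delta+\sum_g\bar\Theta(g)\big(I-\pi(g)\big).
\]
By symmetry, the last sum is self-adjoint, with quadratic form $\frac12\sum_g\bar\Theta(g)\|\pi(g)v-v\|^2$. Writing $g$ as a product of $|g|$ generators shows that
\[
 \|\pi(g)v-v\|^2\le|g|^2\sum_{s\in S}\|\pi(s)v-v\|^2=2|S|\,|g|^2\langle\Delta v,v\rangle.
\]
Since $|S|\,\|\Theta\|_W\le\frac14$, the last sum lies between $-\Delta/4$ and $\Delta/4$. So if also $\lambda\ge\frac12$, then $\chi^{-1}I+\Delta/4\le\pi(\bar\tau)^{-1}\le\chi^{-1}I+2\Delta$. Inversion reverses the order of positive invertible operators, and hence
\begin{equation}\label{e:ir}
 (I+2\chi\Delta)^{-1}\le\pi(\bar\tau/\chi)\le(I+\chi\Delta/4)^{-1}\qquad\text{for every }\pi.
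\end{equation}

\subsubsection*{The bootstrap}
Still assuming that $b(p)\le\vep$, we show that $b(p)\le C/N$. For $F\ge0$,
\[
 (J*F)(g,i)=p\sum_{s\in S}\bar F(s^{-1}g)\le\frac\lambda N\|\bar F\|_\infty.
\]
By symmetry and the Cauchy--Schwarz inequality, $\bar\tau^{*12}$ is largest at $e$. So \eqref{e:sigma3} gives
\begin{equation}\label{e:boot}
 b(p)\le64\,\|J*\tau^{*12}\|_\infty\le\frac{80}N\,\bar\tau^{*12}(e).
\end{equation}
If $\lambda\le\frac12$, then counting paths gives $\chi\le2$, and so $\bar\tau^{*12}(e)\le2^{12}$.

If $\lambda\ge\frac12$, let $\pi$ be the regular representation. The functional $\tr P:=\langle P\delta,\delta\rangle$ is a positive trace on the $C^*$-algebra generated by $\pi(\Gamma)$. If $0\le P_0\le P_1$ in this algebra, then $\tr P_0^{12}\le\tr P_1^{12}$. Indeed, for $P_t=P_0+t(P_1-P_0)$ the derivative of $\tr P_t^{12}$ is $12\tr\big(P_t^{11/2}(P_1-P_0)P_t^{11/2}\big)\ge0$. With $z=(1+4/\chi)^{-1}<1$, the upper bound in \eqref{e:ir} reads $\pi(\bar\tau)\le4z\sum_{j\ge0}z^j\pi(D)^j$. Therefore
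\[
 \bar\tau^{*12}(e)=\tr\pi(\bar\tau)^{12}\le4^{12}\sum_{j\ge0}\binom{j+11}{11}D^{*j}(e).
\]
By Varopoulos' theorem \cite{VSC92}, volume growth at least $c_dr^d$ implies $D^{*j}(e)\le C_dj^{-d/2}$. We may take $d=26$, so the last sum is a finite constant.

Thus \eqref{e:boot} gives $b(p)\le C/N$. For large $N$, we have shown that $b(p)\le\vep$ implies $b(p)\le\vep/2$. By continuity, $b(p)\le\vep/2$ for all $p<p_c$. Then $\tau_p^{*3}(o)\le2$ for all $p<p_c$, by \eqref{e:polygons} below. Each $\tau_p(x)$ is left-continuous in $p$, so the triangle condition follows by monotone convergence.

\subsubsection*{The comparison}
Since $p_c\ge1/(N|S|)$, the bound \eqref{e:ir} holds for all $p\in[p_c/2,p_c)$. The law $\nu$ of $X_\zeta$ satisfies $\pi(\nu)=(I+\chi\Delta)^{-1}$. The function $\kappa(t):=1-(1+t)^{-1}$ satisfies $\kappa(t/4)\ge\kappa(t)/4$ and $\kappa(2t)\le2\kappa(t)$ for $t\geq 0$. So \eqref{e:ir} implies
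\[
 \tfrac14\big(I-\pi(\nu)\big)\le I-\pi(\bar\tau/\chi)\le2\big(I-\pi(\nu)\big).
\]
With the representation and the vector of \eqref{e:schoen}, this becomes
\[
 \tfrac14\,\E\big[1-\exp(-a\psi(X_\zeta))\big]\le\av{1-\exp(-a\psi)}\le2\,\E\big[1-\exp(-a\psi(X_\zeta))\big].
\]
Divide by $a$ and let $a\downarrow0$. Monotone convergence gives \eqref{e:compare}. This proves Proposition~\ref{prop:compare} subject to the claim. \qed

\begin{proof}[Proof of Claim \ref{claim:lace}]
Let $\tilde\tau:=J*\tau$, and write $F(u,v)$ for $F(u^{-1}v)$. The lace expansion of Hara and Slade \cite{HS90} provides nonnegative functions $\Pi^{(0)},\Pi^{(1)},\dots$ such that, for all $M\ge1$ and with $\Pi_M:=\sum_{n=0}^M(-1)^n\Pi^{(n)}$,
\begin{equation}\label{e:lace}
 \big|\tau-(\delta+\Pi_M)*(\delta+J*\tau)\big|\le\Pi^{(M)}*J*\tau.
\end{equation}
They satisfy $\Pi^{(0)}(x)\le\tau(x)^2-\delta(x)$ and, for $n\ge1$,
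\begin{equation}\label{e:diagram}
 \Pi^{(n)}(x)\le\sum_{\substack{u_0,\dots,u_{n-1}\\w_0,\dots,w_{n-1}}}Q_0(u_0,w_0)\Big[\prod_{i=1}^{n-1}Q_1(u_{i-1},w_{i-1};u_i,w_i)\Big]Q_2(u_{n-1},w_{n-1};x),
\end{equation}
where
\begin{align*}
 Q_0(u,w)&:=\tau(o,u)\tau(u,w)\tau(w,o),\\
 Q_1(u,w;u',w')&:=\sum_{t,z}\tau(w,z)\tau(t,z)\tau(z,u')\\
 &\qquad\quad\times\big[\tilde\tau(u,t)\tau(t,w')\tau(w',u')+\tilde\tau(u,w')\tau(w',t)\tau(t,u')\big],\\
 Q_2(u,w;x)&:=\sum_{t,z}\tilde\tau(u,t)\tau(w,z)\tau(t,z)\tau(t,x)\tau(z,x).
\end{align*}
These statements use no property of the lattice. They are derived for an arbitrary finite graph in \cite[Sections 3 and 4]{BCHSS05}. To obtain them on $G_N$, apply them on an increasing sequence of balls and take subsequential pointwise limits of the coefficients. Dominated convergence applies, because the right-hand side of \eqref{e:diagram} is summable when $\chi<\infty$.

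Write $b=b(p)$. We have $W\tilde\tau\le\tilde\sigma$. The BK inequality gives $\tau\le\delta+\tilde\tau$, so $\delta\le\sigma\le\delta+\tilde\sigma$. It follows that
\begin{equation}\label{e:polygons}
 \|\tilde\sigma*\sigma^{*j}\|_\infty\le b\qquad\text{and}\qquad\|\sigma^{*j}\|_\infty\le1+jb\le2\qquad\text{for }0\le j\le3.
\end{equation}
Each diagram in \eqref{e:diagram} contains a chain of lines from $o$ to $x$, and $W\ge1$ is symmetric and submultiplicative. So $W(x)\Pi^{(n)}(x)$ is bounded by the right-hand side of \eqref{e:diagram} with $\tau$ and $\tilde\tau$ replaced by $\sigma$ and $\tilde\sigma$. We make this replacement and sum from right to left, using \eqref{e:polygons}.
\begin{itemize}
\item In $Q_2$, the sum over $x$ gives $\sigma^{*2}(t,z)\le2$. The sum over $t,z$ then gives $(\tilde\sigma*\sigma^{*2})(u,w)\le b$.
\item In the first term of $Q_1$, the sum over $u',w'$ gives $\sigma^{*3}(t,z)\le2$. The sum over $t,z$ again gives at most $b$.
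\item In the second term of $Q_1$, the sum over $u'$ gives $\sigma^{*2}(t,z)\le2$. The sum over $w',t,z$ gives $(\tilde\sigma*\sigma^{*3})(u,w)\le b$.
\item The sum of $Q_0$ is $\sigma^{*3}(o)\le2$.
\end{itemize}
Hence $\|\Pi^{(n)}\|_W\le(4b)^n$ for $n\ge1$. Also $\|\Pi^{(0)}\|_W\le(\tilde\sigma*\sigma)(o)\le b$.

So $\Pi_M$ converges to a function $\Pi$ with $\|\Pi\|_W\le9b\le\frac12$, and \eqref{e:lace} becomes $\tau=(\delta+\Pi)*(\delta+J*\tau)$. By the Neumann series, $\delta+\Pi$ has an inverse $\delta-\Theta$ with $\|\Theta\|_W\le18b$. Multiplying by it on the left gives $(\delta-J-\Theta)*\tau=\delta$. Now substitute $x^{-1}$ for $x$. This reverses convolutions and fixes $\tau$ and $J$, so $\tau*(\delta-J-\Theta')=\delta$, where $\Theta'(x)=\Theta(x^{-1})$. A left inverse and a right inverse in $\ell^1$ coincide, and so $\Theta'=\Theta$.
\end{proof}

\section{The proof of Proposition \ref{prop:groups}}\label{sec:groups}

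For $x\ge1$ let $u(x):=\varphi(x^2)/x$ and $v(x):=x/u(x)$. By \eqref{e:phi}, both functions are continuous and nondecreasing, and both equal $1$ at $x=1$.

If one of them is bounded, a lamplighter group suffices. In both cases we use the generators that optionally flip the current lamp, move the cursor to a neighboring site, and optionally flip the lamp there.
\begin{itemize}
\item If $u$ is bounded, then $\varphi(n)$ is of order $\sqrt n$. Take $\Gamma=\Z_2\wr\Z$, with $h$ the position of the cursor, $\psi=|h|$ and $k=\lceil\sqrt n\,\rceil$. Then (i) is clear, and (ii) follows from $|g|\le C(1+R(\omega))$.
\item If $v$ is bounded, then $\varphi(n)$ is of order $n$. Take $\Gamma=\Z_2\wr\Z^3$, with $h$ the sum of the coordinates of the cursor, $\psi$ the number of lit lamps and $k=1$. Then $\E[\psi(X_j)]$ is half the expected range of a transient walk, which gives (i). Part (ii) follows from $|g|\le L(\omega)=T_1(\omega)$.
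\end{itemize}
From now on we assume that $u$ and $v$ are unbounded, and we follow the construction of \cite{BZ21}.

\subsubsection*{The scales}
Let $x_0=1$, and let $x_{s+1}$ be the smallest $x$ such that $u(x)\ge8u(x_s)$ and $v(x)\ge8v(x_s)$. Put $l_s:=u(x_s)$, $k_0:=0$, and $k_s:=\lfloor v(x_s)\rfloor$ for $s\ge1$. Then $k_1\ge8$, $k_{s+1}\ge8k_s$ and $l_{s+1}\ge8l_s$. For $x\in[x_s,x_{s+1}]$ we have
\begin{equation}\label{e:scales}
 \max\Big\{l_s,\frac x{v(x_{s+1})}\Big\}\le u(x)\le8\max\Big\{l_s,\frac x{v(x_{s+1})}\Big\}.
\end{equation}
The first inequality follows from monotonicity. For the second, minimality of $x_{s+1}$ implies that either $u(x_{s+1})=8l_s$, or $v(x_{s+1})=8v(x_s)\le8v(x)$.

\subsubsection*{The group}
Let $A:=\Z_2\times\Z_2^3$ and $B:=\Z_2^3$. We need finite lamp groups on which random walk has linear speed until it has moved a distance comparable to the diameter.

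\begin{claim}\label{claim:lamps}
For every $l\ge8$ there is a finite group $F$ of derived length at most three, generated by copies of $A$ and $B$, with the following properties. The constants are universal.
\begin{enumerate}
\item There is a homomorphism $F\to A\times B$ that is the identity on $A$ and on $B$.
\item The diameter of $F$ with respect to $A\cup B$ is at most $Cl$.
\item There is a function $\theta$ on $F$ such that $\theta(g^{-1}g')$ is an $\ell^1$ (pseudo)distance, $\theta\le1$ on $A\cup B$, and $\E[\theta(Y)]\ge c\min\{i,l\}$ whenever $Y$ is an alternating product of independent uniform elements of $A$ and $B$ with $i$ factors from $A$.
\end{enumerate}
\end{claim}

We prove the claim at the end of this section. Let $F_0:=A\times B$, and for $s\ge1$ let $F_s$ and $\theta_s$ be given by the claim with $l=l_s$. We define $\Gamma$ as a subgroup of $\prod_{s\ge0}(F_s\wr\Z)$. Its elements are pairs $((\eta_s)_{s\ge0},h)$, where $h\in\Z$ is a common cursor and $\eta_s:\Z\to F_s$ is the lamp configuration of \emph{layer} $s$. It is generated by the \emph{letters} $t^{\pm1}$, $a\in A$ and $b\in B$, which act by right multiplication as follows.
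\begin{itemize}
\item The letter $t^{\pm1}$ moves the cursor by $\pm1$.
\item The letter $a$ multiplies $\eta_s(h)$ on the right by $a$, in every layer $s$.
\item The letter $b$ multiplies $\eta_s(h+k_s)$ on the right by $b$, in every layer $s$.
\end{itemize}
The group $\Gamma$ has derived length at most four. It maps onto $F_0\wr\Z$, so it has exponential growth. The subgroups $A$ and $B$ commute in $\Gamma$, and we take
\[
 S:=\{g\,t^{\pm1}g':g,g'\in A\times B\}.
\]
Each element of $S$ has only one such expression, as one sees in layer $0$. So in a step of the random walk, $g$, $g'$ and the sign are independent and uniform. Every letter has word length at most two, and $h$ is a height function.

Fix a large $n$, put $x=\sqrt n$, and let $s$ be such that $x\in[x_s,x_{s+1}]$. Note that $\varphi(n)=x\,u(x)$.

\subsubsection*{Proof of (i)}
Let $\psi_0:=|h|$, and let $\psi_m(g):=\sum_y\theta_m(\eta_m(y))$ for $m\ge1$. Each $\psi_m(g^{-1}g')$ is an $\ell^1$ distance. So $\psi_m$ is CND and subadditive, and $\psi_m(g)\le4|g|$.

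Let $m\ge1$ and $j\ge n$, and condition on the path of the cursor up to time $j$. The lamp $\eta_m(y)$ receives an independent uniform letter of $A$ whenever the cursor is at $y$, and one of $B$ whenever the cursor is at $y-k_m$. After merging consecutive letters of the same kind, it is an alternating product as in Claim~\ref{claim:lamps}(3). It has at least $i$ factors from $A$ if the cursor has hit $y$ and then made $i-1$ round trips to $y-k_m$.

For $y\ge0$, the strong Markov property and symmetry show that the time needed for this has the law of the hitting time of $y+2(i-1)k_m$ by simple random walk on $\Z$. Take $i=\lceil x/k_m\rceil$ and $0\le y\le x$. This level is then at most $3\sqrt n$, so it is hit by time $n$ with probability at least $c$. Summing over $y$ gives
\[
 \E[\psi_m(X_j)]\ge c\,x\min\{x/k_m,\,l_m\}.
\]
Also $\E[\psi_0(X_j)]\ge cx=cxl_0$. If $s\ge1$, then $x/k_s\ge x_s/v(x_s)=l_s$. Moreover, both $x/k_{s+1}$ and $l_{s+1}$ are at least $x/v(x_{s+1})$. By \eqref{e:scales}, the function $\psi:=\psi_s+\psi_{s+1}$ satisfies
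\[
 \E[\psi(X_j)]\ge c\,x\big(l_s+x/v(x_{s+1})\big)\ge c\,\varphi(n).
\]

\subsubsection*{Proof of (ii)}
Write $\eta_0(y)=(\alpha(y),\beta(y))\in A\times B$. For every element of $\Gamma$, the image of $\eta_m(y)$ in $A\times B$ is $(\alpha(y),\beta(y-k_m))$.

The \emph{width} of a word in the letters is the difference between the largest and the smallest position of its cursor. If the width is less than $k_m$, then no site of layer $m$ receives letters of both kinds, and so $\eta_m(y)=\alpha(y)\beta(y-k_m)$. That is,
\begin{equation}\label{e:width}
 \text{for words of width less than $k_m$, layer $0$ determines layer $m$.}
\end{equation}

Let $k:=\min\{\lfloor k_{s+1}/3\rfloor,\lceil x\rceil\}$. By \eqref{e:scales}, $n/k\le C(x^2/v(x_{s+1})+x)\le C\varphi(n)$, as required. Let $\omega$ be a path from $e$ to $g$, and write $R=R(\omega)$ and $T_k=T_k(\omega)$.

We first match layer $0$ and the layers above $s$. Cut $\omega$ each time that its height first differs by $k$ from the height at the previous cut. This gives at most $T_k+1$ pieces. Each piece spells a word whose cursor stays within distance $k$ of its starting point. Replace it by a word of at most $Ck$ letters that sweeps this interval, sets layer $0$ to the same values, and ends at the same position. Both words have width at most $2k<k_{s+1}$, so by \eqref{e:width} they also agree in all layers above $s$. The product $g'$ of the new words satisfies
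\begin{equation}\label{e:gprime}
 |g'|\le Ck(T_k+1).
\end{equation}

Say that $w\in\Gamma$ has \emph{type} $(m,\varrho)$ if $h(w)=0$, if $w$ is trivial in layer $0$ and in all layers above $m$, and if $w$ is represented by a word whose cursor stays in $[-\varrho,\varrho]$. Then $gg'^{-1}$ has type $(s,R+k)$. We clear its remaining layers one at a time, from the top.

Let $w$ have type $(m,\varrho)$ with $m\ge1$. Its layer $m$ is supported in $[-\varrho,\varrho+k_m]$, and it takes values in the kernel of $F_m\to A\times B$. Cover $[-\varrho,\varrho+k_m]$ by at most $2\varrho/k_m+2$ consecutive windows $[y_0,y_0+k_m)$, starting at $y_0=-\varrho$. For each site $y$ in a given window, use Claim~\ref{claim:lamps}(2) to write
\[
 \eta_m(y)=a_1(y)b_1(y)\cdots a_M(y)b_M(y),\qquad M\le Cl_m,
\]
where trivial letters are allowed. Sweep the cursor $M$ times from right to left over $[y_0-k_m,y_0+k_m)$, returning to the right end after each sweep. In sweep $i$, for each $y$ in the window, write $a_i(y)$ when the cursor is at $y$, and write $b_i(y)$ when it is at $y-k_m$.

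This word has at most $Cl_mk_m$ letters. In layer $m$ it produces the values $\eta_m(y)$ on the window and changes nothing else. It is trivial in layer $0$, because these values lie in the kernel. Its width is less than $2k_m<k_{m+1}$, so by \eqref{e:width} it is also trivial in all layers above $m$.

Treat the windows in turn, and then return the cursor to $0$. We obtain an element $w'$ with $|w'|\le Cl_m(\varrho+k_m)$ such that $ww'^{-1}$ has type $(m-1,\varrho+2k_m)$. An element of type $(0,\varrho)$ is the identity. The sequences $k_m$ and $l_m$ grow at least geometrically, so applying this step for $m=s,\dots,1$ gives
\[
 |gg'^{-1}|\le Cl_s(R+k+k_s).
\]
We combine this with \eqref{e:gprime}. Since $k,k_s\le2\sqrt n$ and $1\le l_s\le\varphi(n)/\sqrt n$, the result is \eqref{e:word}. This proves Proposition~\ref{prop:groups} subject to the claim. \qed

\begin{proof}[Proof of Claim \ref{claim:lamps}]
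Let $m=\lceil l^{1/3}\rceil$ and $V=\Z_m^3$. We work in the group $\Z_2^V\rtimes\mathrm{Sym}(V)$, whose elements consist of a configuration of lamps on $V$ and a permutation of $V$. To $(\epsilon,a)\in A=\Z_2\times\Z_2^3$ we associate the element that flips the lamp at $0$ if $\epsilon=1$, and that applies $y_j\mapsto-y_j$ in each coordinate $j$ with $a_j=1$. This is a homomorphism, because these maps fix $0$. To $b\in B$ we associate the map that applies $y_j\mapsto1-y_j$ in each coordinate with $b_j=1$. Let $F'$ be the group that these elements generate. It is an extension of a product of dihedral groups by an abelian normal subgroup, so its derived length is at most three.

Let $F$ be the subgroup of $F'\times(A\times B)$ generated by the diagonal copies of $A$ and $B$. It has derived length at most three, and it satisfies (1).

Each unit translation of $V$ is a product of two letters. Any element of $F'$ is obtained by touring $V$ while flipping lamps, moving to the final position, and applying one reflection letter. So $F'$ has diameter $M\le Cm^3\le Cl$. The kernel of $F\to F'$ has at most $2^7$ elements, and the balls of radius $M$ around them cover $F$. A shortest path has at most $2M+1$ vertices in each ball. So $F$ has diameter at most $2^7(2M+1)$, which is (2).

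Let $\theta$ be the number of lit lamps. Then $\theta(g^{-1}g')$ is a Hamming distance, and $\theta\le1$ on $A\cup B$. A letter of $B$ at either end of a product does not change $\theta$, so we may assume that $Y=(\epsilon^1,a^1)b^1\cdots(\epsilon^i,a^i)b^i$. The bit $\epsilon^j$ is added to the lamp at
\[
 y^j:=a^1b^1\cdots a^{j-1}b^{j-1}(0).
\]
Given these positions, the lamps at the visited sites are independent and uniform. Hence $\E[\theta(Y)]=\frac12\E[\#\{y^1,\dots,y^i\}]$.

The increment $y^{j+1}-y^j$ equals $a^jb^j(0)$, up to signs that are determined by the earlier letters. So $(y^j)$ is a random walk on $V$ whose three coordinates are independent, with steps $0,1,-1$ of probabilities $\frac12,\frac14,\frac14$. In particular,
\[
 \P(y^j=y^{j'})\le C(1+|j-j'|)^{-3/2}+Cm^{-3}.
\]
By the Cauchy--Schwarz and Jensen inequalities,
\[
 \E[\#\{y^1,\dots,y^i\}]\ge\frac{i^2}{\sum_{j,j'\le i}\P(y^j=y^{j'})}\ge\frac{c\,i^2}{i+i^2m^{-3}}\ge c\min\{i,l\}.
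\]
This is (3).
\end{proof}

\end{document}
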